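\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}

\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\T{{\bf T}}
\def\<{\langle}
\def\>{\rangle}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\def\cZ{\mathcal{Z}}
\def\ep{\varepsilon}
\def\hb{\hfill\vrule height0.18cm width0.14cm\medskip}
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}
\numberwithin{equation}{section}

\title{Nonlinear stability of elliptic relative equilibria of\\
the spatial charged and classical $N$-body problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we pass from the linear to the nonlinear stability of elliptic relative equilibria, with perturbations in three-dimensional space and with no smallness assumption on the eccentricity. For all masses and charges and all but finitely many eccentricities, an elliptic triangle solution of the three-body problem is a density point of quasi-periodic motions which stay near it forever if and only if it is linearly stable. For almost every linearly stable eccentricity, all nearby motions stay near it for exponentially long times. The latter property is also proved for almost all elliptic Maxwell rings with at least seven satellites and a large central mass. The main obstacle is a vertical resonance which is present for all values of the parameters. We control it by a variational identity valid for any number of bodies.
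\end{abstract}

\section{Main results}

We study $N\ge3$ particles in $\R^3=\C\times\R$ with masses $m_j>0$, charges $e_j\in\R$ and positions $q_j$, subject to gravitational and electrostatic forces. Their motion is governed by
\begin{equation}\label{newton}
m_j\ddot q_j=\frac{\partial U}{\partial q_j},\qquad U(q)=\sum_{j<k}\frac{m_jm_k-e_je_k}{|q_j-q_k|}.
\end{equation}
The classical problem is the case of vanishing charges. We call $\C$ the horizontal and $\R$ the vertical factor. We work in $\cX=\{q\;|\;\sum m_jq_j=0\}$ with the scalar product $\<q,q'\>=\sum m_j\,q_j\cdot q_j'$, which is used for gradients, Hessians and orthogonal complements. With $p=\dot q$, the action of a $2\pi$-periodic loop and the Hamiltonian are
$$\cA(q)=\int_0^{2\pi}\Big(\frac12|\dot q|^2+U(q)\Big)dt,\qquad H(q,p)=\frac12|p|^2-U(q).$$

Let $a\in\C^N$ be a non-collinear central configuration with $\nabla U(a)=-a$. Let $\zeta(t)=r\exp(i\theta)$, with $r=(1-e^2)/(1+e\cos\theta)$, be the direct $2\pi$-periodic solution of $\ddot\zeta=-\zeta/|\zeta|^3$ with eccentricity $e$ and $\theta(0)=0$. Then $q(t)=(\zeta(t)a,0)$ solves (\ref{newton}), and is called an {\it elliptic relative equilibrium}.

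Write the Hessian of $U$ at $a$ as $K-1$ on horizontal vectors and as $-L$ on vertical ones. Let $\cZ$ be the plane of vertical vectors spanned by ${\rm Re}\,a$ and ${\rm Im}\,a$. Homogeneity and rotation invariance give
\begin{equation}\label{sym}
Ka=3a,\qquad K(ia)=0,\qquad L=1\ \mbox{ on }\cZ.
\end{equation}
Let $\cW$ be the orthogonal complement of $\C a$ among the horizontal vectors of $\cX$, and $\cW'$ that of $\cZ$ among the vertical ones. In the rotating and pulsating coordinates of Meyer and Schmidt (\cite{MS}, 2005), with $\theta$ as time, the horizontal and vertical {\it essential parts} of the linearized system are
\begin{align}
A_e\xi:=-\xi''-2i\xi'+\frac{K\xi}{1+e\cos\theta}&=0,\qquad \xi\in\cW,\label{hor}\\
Y''+Y+\frac{(L-1)Y}{1+e\cos\theta}&=0,\qquad Y\in\cW'.\label{ver}
\end{align}
Together they have $d=3N-7$ degrees of freedom. {\it Linear stability} means that their monodromy matrices are diagonalizable with all eigenvalues on the unit circle.

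For $N=3$ we speak of {\it elliptic triangle solutions}. Here $\cW'=0$. Zhou and Long (\cite{ZL}, 2015) showed that, for all charges, $K$ has the eigenvalues $(3\pm\sqrt{9-\beta})/2$ on $\cW$, where
$$\beta=\frac{36(m_1m_2\sin^2\theta_3+m_1m_3\sin^2\theta_2+m_2m_3\sin^2\theta_1)}{(m_1+m_2+m_3)^2}\in(0,9]$$
and $\theta_1,\theta_2,\theta_3$ are the angles of the triangle. So the linear problem is that of Lagrange's equilateral solution. Its circular case was settled by Gascheau (\cite{Ga}, 1843) and Routh (\cite{Ro}, 1875). The elliptic case was investigated by Danby (\cite{Da}, 1964), Roberts (\cite{Rb}, 2002), Mart\'{\i}nez, Sam\`a and Sim\'o (\cite{MSS}, 2006), and by Hu, Long and Sun (\cite{HLS}, 2014) through index theory. After the works of Hu, Wu and Zhu \cite{HWZ} and of Wang and Zhou \cite{WZ}, the linear stability diagram was completed by Hu and Wu (\cite{HW}, 2026).

The other classical example is the {\it Maxwell ring} (\cite{Max}, 1859), which consists of $n$ uncharged unit masses at the vertices of a regular polygon and an uncharged mass $m$ at its center. Its linear stability for large $m$ was proved by Moeckel (\cite{Moe}, 1994) for $e=0$ and $n\ge7$, and by Hu, Long and Ou (\cite{HLO}, 2020) for every $e$ and $n\ge8$.

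Our concern is whether the true motions near these solutions stay near them. Let $\cO_e$ be the compact set in phase space formed by the elliptic relative equilibrium and all its images under ${\rm SO}(3)$. Let $B_\rho$ be its $\rho$-neighborhood in the phase space of the {\it spatial} problem. We say that the solution is
\begin{itemize}
\item {\it KAM stable}, if for some $C$ the points of $B_\rho$ whose motion is quasi-periodic and stays in $B_{C\rho}$ for all time fill a proportion of the volume of $B_\rho$ which tends to $1$ as $\rho\to0$;
\item {\it exponentially stable}, if for some $C,\alpha>0$ and all small $\rho$, every motion starting in $B_\rho$ stays in $B_{C\sqrt\rho}$ for $|t|\le\exp(\rho^{-\alpha})$.
\end{itemize}

The earlier theorems of this kind known to us concern circular or nearly circular motions. The planar circular restricted three-body problem was treated by Leontovich (\cite{Le}, 1962), Deprit and Deprit-Bartholom\'e (\cite{DD}, 1967) and Markeev (cf. \cite{Mar1}). Benettin, Fass\`o and Guzzo (\cite{BFG}, 1998) obtained exponential estimates in the spatial circular restricted problem. Yu (\cite{Yu}, 2019) treated the circular solution of the planar problem with three positive masses. Closest to the present paper are the works of Markeev (\cite{Mar2}, \cite{Mar3}, 2021). Using normal forms found by computer algebra, he proved formal stability, stability for most initial conditions and exponential estimates in the spatial restricted problem with sufficiently small eccentricity.

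The spatial problem has a specific difficulty. By (\ref{sym}), all linearized motions in $\cZ$ have exactly the period of the orbit, and only half of them come from rotations. The other half leave one resonant degree of freedom for all masses and all $e$. It contributes a quartic form $Q$ to the normal form, and a change of sign of $Q$ can make a linearly stable solution unstable (cf. \cite{Mar1}). We determine the sign of $Q$ for all $e$ without computing the normal form. This leads to the following results.

\begin{stm}{Theorem 1.1}
Fix any masses and charges for which the three-body problem has a non-collinear central configuration $a$ as above.

(i) For every $e\in(0,1)$ outside a finite set depending only on $\beta$, the elliptic triangle solution is KAM stable if and only if it is linearly stable.

(ii) For almost every $e$ for which it is linearly stable, it is exponentially stable, and $B_{C\sqrt\rho}$ can be replaced by $B_{C\rho}$.
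\end{stm}

By Proposition 5.1 below, the linearly stable eccentricities form an open interval. Hence every linearly stable triangle solution with $e>0$, without exception, is accumulated by a set of quasi-periodic motions of positive measure. This interval is non-empty also for $\beta$ slightly larger than $1$, when the circular solution is unstable.

\begin{stm}{Theorem 1.2}
For every $n\ge7$ and $e_*\in(0,1)$ there is $m_*$ such that, for almost every $m>m_*$, the elliptic Maxwell ring is exponentially stable for almost every $e\in(0,e_*)$.
\end{stm}

Both theorems follow from a criterion which involves only the linearized system. Call an interval of eccentricities {\it stable} if on it the monodromy matrix of (\ref{hor}) is strongly linearly stable (its eigenvalues lie on the unit circle and are Krein definite), and so are those of the scalar equations into which (\ref{ver}) splits. By the theorems of Floquet and Rellich (cf. \cite{Ka}, Section II.6), periodic linear symplectic changes, analytic in $e$, then bring the Hamiltonians of (\ref{hor}) and (\ref{ver}) together to the form
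$$\nu(e)\cdot I=\sum_{j=1}^d\nu_j(e)I_j,\qquad I_j=\frac12(x_j^2+y_j^2).$$
We put $\omega(e)=(1,\nu(e))\in\R^{1+d}$, and define the {\it order} of $k=(k_0,\dots,k_d)\in\Z^{1+d}$ as $|k_1|+\dots+|k_d|$. We write $A_e>0$ if $A_e$ is positive definite on $2\pi$-periodic loops in $\cW$. Thus $A_0>0$ is an algebraic condition on the circular solution.

\begin{stm}{Theorem 1.3}
Let $N\ge3$, suppose $A_0>0$, and let $e_0\in(0,1)$ lie in an open stable interval.

(i) Suppose that $\det(\nu',\nu'',\dots,\nu^{(d)})\ne0$ at $e_0$, and that $k\cdot\omega(e_0)\ne0$ for all $k\ne0$ of order at most $12d(d+1)+3$. Then the solution with eccentricity $e_0$ is KAM stable.

(ii) Suppose that there are $\nu^*\in\R^d$, $b^*\in(0,\infty)^d$ and $\gamma,\tau>0$ such that
\begin{equation}\label{dio}
|k\cdot\omega(e_0)|\ge\gamma|k|^{-\tau}\qquad\mbox{for all }k\in\Z^{1+d}\setminus\Lambda,
\end{equation}
where $\Lambda$ is the group of integer vectors orthogonal to $(1,\nu^*)$ and $(0,b^*)$. Then the solution is exponentially stable. If $\Lambda=\{0\}$, then $B_{C\sqrt\rho}$ can be replaced by $B_{C\rho}$.
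\end{stm}

A Diophantine vector $\omega(e_0)$ satisfies (\ref{dio}) with $\nu^*=\nu(e_0)$ and $\Lambda=\{0\}$. The general form allows for the further resonances caused by the symmetry of a ring. Our proofs also apply to the restricted problem, where $\cO_e$ is the periodic orbit in the extended phase space $\T\times\R^6$, with $\T=\R/2\pi\Z$.

\begin{stm}{Corollary 1.4}
In the spatial elliptic restricted three-body problem, for every mass ratio and almost every $e\in(0,1)$ for which the triangular libration points are linearly stable, they are KAM stable and exponentially stable.
\end{stm}

We make no claim about Lyapunov stability, since KAM tori do not exclude a slow drift of the remaining orbits.

The rest of the paper has the following plan. Section 2 contains the variational identity, and Section 3 deduces from it that $Q$ is negative definite. Theorem 1.3 is proved in Section 4. Triangles and rings are treated in Sections 5 and 6, and the Appendix supplies the version of the KAM theorem that we use.

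\section{A minimizing property in the resonant vertical directions}

Put $E=\exp(i\theta)$, $\chi=1+e\cos\theta$ and $T=-\partial_\theta^2-2i\partial_\theta$, and let $(\cdot,\cdot)$ be the $L^2$ product on $[0,2\pi]$. Substitute $q=(\zeta X,rY)$ in the action. Using $r^2\dot\theta=\sqrt{1-e^2}$, $\ddot r=(1-e^2)r^{-3}-r^{-2}$ and one integration by parts, we obtain
\begin{equation}\label{puls}
\frac{\cA(q)}{\sqrt{1-e^2}}=\frac12(TX,X)+\frac12\int_0^{2\pi}(|Y'|^2-|Y|^2)\,d\theta+\int_0^{2\pi}\frac{\Phi(X,Y)}{\chi}\,d\theta .
\end{equation}
Here $\Phi(q)=\frac12|q|^2+U(q)$ is invariant under rotations and has a critical point at $(a,0)$, with horizontal Hessian $K$. The {\it first harmonic} of a horizontal loop is the sum of its Fourier terms in $E$ and $E^{-1}$.

\begin{stm}{Lemma 2.1}
Let $\xi$ and $\eta$ be horizontal loops with the same first harmonic $\xi_1$, and let $\xi_*=\xi-\chi\xi_1$. Then
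\begin{equation}\label{key}
(T\eta,\eta)+(\chi^{-1}K\xi,\xi)=((T+K)\xi_1,\xi_1)+(T(\eta-\xi_1),\eta-\xi_1)+(\chi^{-1}K\xi_*,\xi_*).
\end{equation}
If $A_0>0$, the three terms on the right are non-negative, and $A_e>0$ for every $e\in[0,1)$.
\end{stm}

{\bf Proof.} The function $\<K\xi_1,\xi_1\>$ has period $\pi$, so it is orthogonal to $\cos\theta$. Hence $(\chi K\xi_1,\xi_1)=(K\xi_1,\xi_1)=(K\xi,\xi_1)$, and
$$(\chi^{-1}K\xi_*,\xi_*)=(\chi^{-1}K\xi,\xi)-(K\xi_1,\xi_1).$$
Since $TE^k=k(k+2)E^k$, we get (\ref{key}). The second term on the right is non-negative, because $k(k+2)<0$ only for $k=-1$.

All the forms split along $\C a\oplus\cW$. Applying $A_0>0$ to constant loops gives $K>0$ on $\cW$, and $K\ge0$ on $\C a$ by (\ref{sym}). So the third term is non-negative. On $\cW$ we have $T+K=A_0$. For $\xi_1=(xE+yE^{-1})a$, (\ref{sym}) gives
$$((T+K)\xi_1,\xi_1)=2\pi|a|^2\Big(3|x|^2-|y|^2+\frac32|x+\bar y|^2\Big)=\pi|a|^2|3x+\bar y|^2\ge0 .$$
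Finally let $\eta=\xi$ take values in $\cW$. If (\ref{key}) vanishes, then $\xi_1=\xi_*=0$, so $\xi=0$. \hb

For three bodies, $A_e>0$ was proved in \cite{HLS} by index theory. The identity (\ref{key}) also controls the vertical directions in which the second variation vanishes.

\begin{stm}{Theorem 2.2}
Suppose $A_0>0$. Let $q^s=(\zeta a+O(s^2),\,sz+O(s^3))$ be a smooth family of $2\pi$-periodic loops in $\cX$, where $z(t)\in\cZ$ solves $\ddot z=-z/r^3$. Suppose that $z$ is not the variation of $(\zeta a,0)$ under a constant infinitesimal rotation. Then
$$\cA(q^s)=\cA(q^0)+cs^4+O(s^5)\qquad\mbox{with }c>0.$$
\end{stm}

{\bf Proof.} In the variables of (\ref{puls}) we have $X^s=a+s^2\eta+O(s^3)$ and $Y^s=sY+O(s^3)$, where $Y\in\cZ$ and $Y''+Y=0$. Thus $Y_j=\psi\cdot a_j={\rm Re}(\psi\bar a_j)$ with $\psi=c_1E+c_2E^{-1}$ and $c_1,c_2\in\C$. If $c_1=0$, then $z_j=c_2\cdot(\zeta a_j)$ comes from a constant infinitesimal rotation. So $c_1\ne0$.

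Let $\Omega(\theta)$ be the skew-symmetric map $(x,y)\mapsto(-y\psi,\psi\cdot x)$ of $\C\times\R$, acting on each body. Then
$$\exp(s\Omega)(a,0)=\Big(a-\frac{s^2}2(\psi\cdot a)\psi,\ s\,\psi\cdot a\Big)+O(s^3).$$
Therefore $\exp(-s\Omega)(X^s,Y^s)=(a+s^2\xi,0)+O(s^3)$, where
\begin{equation}\label{tilt}
\xi=\eta+\frac12(\psi\cdot a)\psi=\eta+\frac14\big(|\psi|^2a+\psi^2\bar a\big).
\end{equation}
By rotation invariance, $\Phi(X^s,Y^s)=\Phi(a,0)+\frac12s^4\<K\xi,\xi\>+O(s^5)$. The middle term of (\ref{puls}) is $O(s^6)$ because $Y''+Y=0$. Since $Ta=0$, the asserted expansion holds, and $2c/\sqrt{1-e^2}$ equals the left side of (\ref{key}). By (\ref{tilt}), $\xi-\eta$ contains only even powers of $E$. Hence Lemma 2.1 applies, and $c\ge0$.

Suppose $c=0$. The first and third terms of (\ref{key}) show that the $\cW$-components of $\xi_1$ and $\xi_*$ vanish, and hence so does that of $\xi$. Let $b$ be the $\cW$-component of $\bar a$. It is non-zero because $a$ is not collinear. By (\ref{tilt}) the $\cW$-component of $\eta$ is $-\psi^2b/4$, which contains the term $-c_1^2E^2b/4\ne0$. Then the second term of (\ref{key}) is positive, a contradiction. \hb

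\section{The reduced system and the resonant part of its normal form}

Fix $e_0\in(0,1)$ and put $\mu=|a|^2=U(a)$. Let $(C_1,C_2,G)$ be the angular momentum. On the elliptic relative equilibrium, $H=-\mu/2$, $C_1=C_2=0$ and $G=\mu\sqrt{1-e^2}$. Near $\cO_{e_0}$ we consider the manifold
$$\cN=\{H=-\mu/2,\ C_1=C_2=0,\ G>0\},$$
and we define the first integral $e$ on $\cN$ by $G=\mu\sqrt{1-e^2}$. We use the following primitive of the symplectic form, where $X_H$ and $X_G$ are the Hamiltonian vector fields:
\begin{equation}\label{lambda}
\lambda=\<p,dq\>-2\,d\<p,q\>,\qquad \lambda(X_H)=-2H,\qquad\lambda(X_G)=G .
\end{equation}
Since $\{C_1,C_2\}=\pm G\ne0$, the invariant manifold $\{C_1=C_2=0\}$ is symplectic. Hence $X_H$ spans the kernel of $d\lambda$ on $\cN$. Let $\iota$ be the reflection in the horizontal plane. It preserves $\cN$ and $\lambda$. For $u=(x_j,y_j)_{1\le j\le d+1}$ put $\lambda_0=\frac12\sum(y_jdx_j-x_jdy_j)$.

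\begin{stm}{Proposition 3.1}
Near $\cO_{e_0}\cap\cN$, the manifold $\cN$ has analytic coordinates $(\ell,g,e,u)$, with $\ell,g\in\T$ and $u=(w,v)\in\R^{2d}\times\R^2$, with the following properties.

(i) The set $u=0$ consists of the elliptic relative equilibria. Rotations about the vertical axis translate $g$. The map $\iota$ changes the signs of $v$ and of the coordinates of $w$ corresponding to $\cW'$, and fixes the other coordinates.

(ii) There are $\iota$-invariant analytic functions $S$ and $F(\ell,u;e)=O(|u|^2)$ with
\begin{equation}\label{form}
\lambda=\lambda_0+G\,dg+(\mu-F)\,d\ell+dS .
\end{equation}
So with $\ell$ as time, $u$ follows the Hamiltonian $F$, and $dg/d\ell=\partial F/\partial G$.

(iii) The quadratic part of $F$ does not depend on $v$. Its monodromy in $w$ is symplectically conjugate to that of (\ref{hor})--(\ref{ver}).
\end{stm}

{\bf Proof.} The phase space is the symplectic direct sum of $\Pi_0=(\C a)^2$, $\Pi_1=(\cW\oplus\cW')^2$ and $\Pi_2=\cZ^2$. The space $\Pi_0$ is invariant and carries the Kepler flow. Along its orbits the linearized flow preserves the three summands. It is given by the essential parts on $\Pi_1$ and by $\ddot z=-z/r^3$ on $\Pi_2$. The monodromy on $\Pi_2$ is the identity, since ${\rm Re}\,\zeta$ and ${\rm Im}\,\zeta$ solve the latter scalar equation.

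At a point of $\Pi_0\cap\cN$, the infinitesimal rotations $X_{C_1}$ and $X_{C_2}$ span a symplectic plane in $\Pi_2$. Its symplectic complement is
$$V=\Pi_2\cap\ker dC_1\cap\ker dC_2 .$$
The planes $V$ are preserved by the linearized flow and contain no non-zero infinitesimal rotation. We have $T\cN=T(\Pi_0\cap\cN)\oplus\Pi_1\oplus V$, and $dG$ vanishes on $\Pi_1\oplus V$.

For a point of $\cN$, let $\ell$ and $g$ be the mean anomaly and the argument of the pericenter of its projection to $\Pi_0$. At $g=0$ take a constant symplectic basis of $\Pi_1$ adapted to $\cW$ and $\cW'$, and a symplectic basis of $V$ which is analytic in $e$ and is transported in $\ell$ by the linearized flow. Extend both to all $g$ by rotation. Let $u=(w,v)$ be the coordinates, in the basis belonging to $(\ell,g,e)$, of the orthogonal projection of the point to $\Pi_1\oplus V$. This gives coordinates satisfying (i).

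On each fiber of $(\ell,g,e)$ the forms $d\lambda$ and $d\lambda_0$ agree at $u=0$. Apply Moser's proof of the Darboux theorem, with radial primitives, on each fiber. It gives an analytic change of $u$ which is independent of $g$, is tangent to the identity and commutes with $\iota$. After this change, $\lambda-\lambda_0=dS$ on the fibers, where $S$ is normalized to vanish at $u=0$.

On $u=0$ we have $\lambda=\mu\,d\ell+G\,dg$. This follows from (\ref{lambda}), because $\lambda(\partial_e)$ vanishes at the pericenter and $\lambda|_{\cN}$ is invariant under the flow. Thus
$$\lambda=\lambda_0+G\,dg+(\mu-F)\,d\ell+F_1\,dG+dS,$$
where $F$ and $F_1$ are $\iota$-invariant, are independent of $g$, and vanish at $u=0$. Replacing $g$ by $g-F_1$ and $S$ by $S+GF_1$ gives (\ref{form}). As $u=0$ is invariant, $F=O(|u|^2)$. Property (iii) follows from the choice of the bases. \hb

Now let $e_0$ lie in an open stable interval. By Floquet's theorem we may assume that the quadratic part of $F$ is $\nu(e)\cdot I$. Let $y_0$ be a momentum conjugate to $\ell$. The flows of $y_0,I_1,\dots,I_d$ define an action of $\T^{1+d}$, and we expand functions of $(\ell,u)$ in Fourier modes $k\in\Z^{1+d}$ with respect to it.

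Let $\Lambda$ be $\{0\}$ or a group as in Theorem 1.3 (ii). In both cases it contains no non-zero element of order $0$ or $1$. Let $\kappa\ge4$, and suppose $k\cdot\omega(e_0)\ne0$ for all $k\notin\Lambda$ of order at most $\kappa$. Birkhoff's procedure gives a periodic symplectic change of $u$, analytic in $e$ near $e_0$, tangent to the identity and commuting with $\iota$, after which
\begin{equation}\label{bnf}
F=\nu(e)\cdot I+Z(\ell,u;e)+O(|u|^{\kappa+1}).
\end{equation}
Here $Z$ is a polynomial in $u$ with terms of degree at least $3$, and all its modes lie in $\Lambda$. The last step of the preceding proof restores (\ref{form}) after these changes.

The polynomial $Z$ has no terms linear in $w$. Its terms free of $w$ are independent of $\ell$ and even in $v$. Hence
\begin{equation}\label{Z}
Z=Q(v;e)+O(|w|^2|u|+|v|^6)
\end{equation}
with a quartic form $Q$.

\begin{stm}{Theorem 3.2}
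If $A_0>0$, then $Q(v;e)<0$ for all $v\ne0$.
\end{stm}

{\bf Proof.} Fix $e$ and $v\ne0$. Let $\Gamma_s$ be the closed curve in $\cN$ given by $\ell\in\T$, $g=0$ and $u=(0,sv)$. By (\ref{form})--(\ref{Z}), its tangent $\partial_\ell$ differs by $O(s^3)$ from a positive multiple of $X_H$, and
$$\oint_{\Gamma_s}\lambda=2\pi\mu-2\pi Q(v;e)s^4+O(s^5).$$
Parametrize $\Gamma_s$ by $t\in\T$ so that $t=0$ at $\ell=0$ and $\lambda(\dot\Gamma_s)$ is constant. The constant is $\mu+O(s^4)$, while $\lambda(X_H)=\mu$. Therefore
\begin{equation}\label{approx}
\dot\Gamma_s=X_H(\Gamma_s)+O(s^3).
\end{equation}
Write $\Gamma_s=(q^s,p^s)$. Since $H=-\mu/2$ on $\Gamma_s$, we have
\begin{equation}\label{act}
\cA(q^s)=\int_0^{2\pi}\Big(\<p^s,\dot q^s\>-H+\frac12|\dot q^s-p^s|^2\Big)dt=3\pi\mu-2\pi Q(v;e)s^4+O(s^5).
\end{equation}

From $\Gamma_{-s}=\iota\Gamma_s$ we get $q^s=(\zeta a+O(s^2),\,sz+O(s^3))$. By (\ref{approx}), $\partial_s\Gamma_s|_{s=0}=(z,\dot z)$ solves the linearized system. At $t=0$ it is a non-zero vertical tangent vector of $\cN$ annihilated by $dw$, so it lies in $V$. Thus $z(t)\in\cZ$, and $z$ does not come from an infinitesimal rotation. Theorem 2.2 and (\ref{act}) give $Q(v;e)<0$. \hb

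\section{Invariant tori and exponentially long times}

In this section we prove Theorem 1.3. The map sending $(\mathcal R,c,q,p)\in{\rm SO}(3)\times(0,\infty)\times\cN$ to $(c^2\mathcal Rq,c^{-1}\mathcal Rp)$ is a submersion onto a neighborhood of $\cO_{e_0}$, whose fibers come from the rotations about the vertical axis. It takes orbits to orbits and multiplies time by $c^3$. The distance of the image from $\cO_{e_0}$ is comparable to $|c-1|+|e-e_0|+|u|$, and $d\ell/dt$ is close to $1$. So it suffices to study the solutions of $F$ with initial data $|e-e_0|\le\rho$, $|u|\le\rho$.

If $\Lambda=\{0\}$, then $Z$ is a polynomial in $I$ and $v$ which is even in $v$. Its lowest part is the quartic
$$Z_4=Q(v;e)+O(|I||v|^2+|I|^2).$$
By Theorem 3.2 the map $u\mapsto(I,Z_4)$ is proper, uniformly for $e$ near $e_0$. So there is $R$ such that
\begin{equation}\label{trap}
|u_0|\le2,\quad|I(u)-I(u_0)|\le1,\quad|Z_4(u)-Z_4(u_0)|\le1\quad\Longrightarrow\quad|u|<R-1 .
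\end{equation}
We also use the following standard estimate (cf. \cite{Py}). If $j\ge1$ and $|f^{(j)}|\ge c$ on an interval, then
\begin{equation}\label{sub}
{\rm meas}\{|f|<\ep\}\le C_j(\ep/c)^{1/j}.
\end{equation}

\smallskip
{\bf Proof of Theorem 1.3 (i).} The eccentricity is a first integral and varies inside the phase space. We use it, in the manner of R\"ussmann \cite{Ru}, to replace the unknown twist in the variables $I$.

{\it Step 1. Action-angle variables.} Let $\kappa_1=6d(d+1)+1$, and take (\ref{bnf}) with $\Lambda=\{0\}$ and $\kappa=2\kappa_1+1$. After the substitution $u\mapsto\rho u$ the Hamiltonian becomes
$$F^\rho=\nu(e)\cdot I+\rho^2Z^\rho(I,v;e)+O(\rho^{2\kappa_1}),\qquad Z^\rho=Z_4+O(\rho^2),$$
where $Z^\rho$ is polynomial in $\rho$. Call $u_*$ {\it regular} if all $I_j(u_*)>0$ and $Z_4(u_*;e_0)$ is not a critical value of $v\mapsto Z_4(I(u_*),v;e_0)$. A polynomial has finitely many critical values, so almost every point is regular.

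Let $u_*$ be regular with $|u_*|\le1$. By (\ref{trap}), the component through $u_*$ of the level set of $(I,Z_4)$ is a torus in $|u|<R-1$. Near it the Liouville--Arnold theorem gives action-angle variables $(J,\phi)\in\cB\times\T^{d+1}$, analytic also in $(e,\rho)$ near $(e_0,0)$, in which $Z^\rho=h(J;e,\rho)$. Here $J_j=I_j$ for $j\le d$, and $2\pi J_{d+1}$ is the area enclosed by the level curve in the $v$-plane. The set $\cB$ is a closed ball with center $J_*=J(u_*)$, so small that the chart lies in $|u|<R$.

Put $h_v=\partial h/\partial J_{d+1}$. It is non-zero at $(J_*;e_0,0)$ by regularity. For $\rho=0$ the function $h$ is homogeneous of degree $2$ in $J$, so $J\cdot\partial_Jh_v=h_v$. Hence, for small $\cB$, $\delta$ and $\rho$,
\begin{equation}\label{twist}
|J_*\cdot\partial_Jh_v|\ge c>0\qquad\mbox{on }B=\cB\times[e_0-\delta,e_0+\delta].
\end{equation}

{\it Step 2. The KAM theorem.} In $y_0+F^\rho$ replace $J$ by $J+(y_1,\dots,y_{d+1})$, and regard $(J,e)\in B$ as a parameter. Up to a constant we obtain $\omega^\rho\cdot y+P$, with the $d+2$ angles $(\ell,\phi)$ and
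$$\omega^\rho=(\omega(e),0)+\rho^2(0,\partial_Jh).$$
We have $P=O(\rho^{2\kappa_1})$, together with its parameter derivatives, for $|y|<\rho^{\kappa_1}$ and angles in a fixed complex strip. For small $\rho$, Lemma A of the Appendix applies with
$$r=\rho^{\kappa_1},\qquad\ep=C\rho^{\kappa_1},\qquad\gamma=\rho^{2d},\qquad\tau=d(d+3).$$
It gives $\omega_*=\omega^\rho+O(\rho^{\kappa_1})$ in $C^d(B)$, and an invariant torus for every parameter outside the sets
$$B^k=\{(J,e)\in B\;|\;|k\cdot\omega_*|<\gamma|k|^{-\tau}\},\qquad 0\ne k=(k',k_v)\in\Z^{1+d}\times\Z .$$

{\it Step 3. The excluded parameters.} Suppose first that $\rho|k_v|\le|k'|$. Then $k\cdot\omega_*=k'\cdot\omega(e)+O(\rho|k'|)$ in $C^d$. The vectors $\omega,\omega',\dots,\omega^{(d)}$ are independent at $e_0$. So for small $\delta$ and $\rho$, independent of $k$, there is $j\in\{0,\dots,d\}$ with $|\partial_e^j(k\cdot\omega_*)|\ge c|k'|$ on all of $B$. If $j=0$, then $B^k$ is empty. Otherwise (\ref{sub}) gives
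$${\rm meas}\,B^k\le C(\gamma|k|^{-\tau})^{1/d}=C\rho^2|k|^{-d-3}.$$
Suppose next that $|k'|<\rho|k_v|$. Then (\ref{twist}) gives $|J_*\cdot\partial_J(k\cdot\omega_*)|\ge c\rho^2|k_v|/2$. Hence ${\rm meas}\,B^k\le C\gamma\rho^{-2}|k|^{-\tau}$, and the same bound as before holds because $d\ge2$. Summing over $k\in\Z^{d+2}$ we get
\begin{equation}\label{bad}
{\rm meas}\bigcup_kB^k=O(\rho^2).
\end{equation}

{\it Step 4. Conclusion.} For fixed $e$, the embeddings of Lemma A define a map from $\cB\times\T^{d+2}$ to the $(J,\ell,\phi)$-space which tends to the identity in $C^1$ as $\rho\to0$, uniformly in $e$. So for small $\rho$ its image contains $\frac12\cB\times\T^{d+2}$, where $\frac12\cB$ is the concentric ball of half the radius, and it increases measures by a factor at most $2$. By (\ref{bad}), the points with $J\in\frac12\cB$ and $|e-e_0|\le\rho$ which lie on none of the invariant tori have measure $O(\rho^2)=o(\rho)$.

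A compact set of regular points of the unit ball is covered by finitely many such half-size charts, for all $(e,\rho)$ near $(e_0,0)$. Such compact sets exhaust the unit ball up to a null set. Returning to the unscaled variables, we find that the proportion of the data $|e-e_0|\le\rho$, $|u|\le\rho$ lying on invariant tori in $|u|\le R\rho$ tends to $1$.

On each torus, $dt/d\ell>0$ and $dg/d\ell$ are analytic and the frequencies are Diophantine. So $t$ and $g$ are sums of linear and quasi-periodic functions of $\ell$, and the motion of the bodies is quasi-periodic in $t$. \hb

{\bf Proof of Theorem 1.3 (ii).} We combine Neishtadt's averaging \cite{Ne} with a definite formal integral, an idea which goes back to Moser \cite{Mo} (cf. also \cite{CPVY}).

Take (\ref{bnf}) with $\kappa=4$. Let $\varrho=\rho$ if $\Lambda=\{0\}$ and $\varrho=\sqrt\rho$ otherwise, and substitute $u\mapsto\varrho u$. Fix a large $R$ and a small $\sigma_0>0$. Let $|\cdot|_\sigma$ be the supremum norm on
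$$D_\sigma=\{|{\rm Im}\,\ell|<\sigma,\ |x_j\pm iy_j|<2R\exp\sigma\ \mbox{ for }1\le j\le d+1\}.$$
For $|e-e_0|\le\rho$ the extended Hamiltonian is $H_0+H_1+f$, where
$$H_0=y_0+\nu(e_0)\cdot I,\qquad H_1=(\nu(e)-\nu(e_0))\cdot I+\varrho^{-2}Z(\ell,\varrho u;e),$$
and $|H_1|_{2\sigma_0}=O(\varrho)$, $|f|_{2\sigma_0}=O(\varrho^3)$.

Let $\bar f$ be the sum of the modes of $f$ in $\Lambda$. It is an average over a subtorus, so $|\bar f|_\sigma\le|f|_\sigma$. The modes satisfy $|f_k|_{\sigma-\delta}\le\exp(-\delta|k|)|f|_\sigma$. By (\ref{dio}), the equation $\{H_0,\Xi\}=\bar f-f$ has a solution with $|\Xi|_{\sigma-\delta}\le C\delta^{-\tau_1}|f|_\sigma$, where $\tau_1=\tau+d+1$. The time-one map of the flow $\Psi^t$ of $\Xi$ replaces $H_1$ by $H_1+\bar f$, and $f$ by
$$f_+=\int_0^1\{H_1+(1-t)\bar f+tf,\ \Xi\}\circ\Psi^t\,dt .$$
Let $M$ be the integer part of $\varrho^{-1/(\tau_1+3)}$, and let $\delta=\sigma_0/(3M)$. By Cauchy's estimates, for small $\varrho$, the flow moves $u$ by at most $C\delta^{-\tau_1-1}|f|_\sigma=o(\delta)$, and
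$$|f_+|_{\sigma-3\delta}\le C\varrho\,\delta^{-\tau_1-2}|f|_\sigma\le\frac12|f|_\sigma .$$

We repeat this step $M$ times. In total $u$ is changed by $O(\varrho^2)$, and on $D_{\sigma_0}$ the Hamiltonian becomes $H_0+\hat H_1+O(2^{-M})$. Here $\hat H_1=H_1+O(\varrho^3)$ has all its modes in $\Lambda$, so it commutes with $b^*\cdot I$ and $y_0+\nu^*\cdot I$. Consequently the functions
$$b^*\cdot I\qquad\mbox{and}\qquad \mathcal H=(\nu(e_0)-\nu^*)\cdot I+\hat H_1$$
vary by $O(2^{-M/2})$ during the time $2^{M/2}$, as long as $|u|\le R$.

If $\Lambda=\{0\}$, the same holds for each $I_j$ and for
$$\rho^{-2}\big(\hat H_1-(\nu(e)-\nu(e_0))\cdot I\big)=Z_4+O(\rho).$$
By (\ref{trap}), a solution starting in $|u|\le2$ cannot reach $|u|=R$ during this time.

If $\Lambda\ne\{0\}$, the scaled initial point satisfies $|u|\le2\varrho$. Since all $b_j^*>0$, we keep $|w|\le C_1\varrho$. By (\ref{Z}) we then have
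$$\mathcal H=(\nu(e)-\nu^*)\cdot I+\varrho^2Q(v;e)+O(\varrho^3).$$
The near conservation of $\mathcal H$ gives $|Q(v;e)|\le C_2$ for small $\varrho$, where $C_1$ and $C_2$ do not depend on $R$. By Theorem 3.2 the solution again cannot reach $|u|=R$, if $R$ was chosen large enough.

In both cases the unscaled solution satisfies $|u|\le2R\varrho$ during the time $2^{M/2}$. This proves (ii). \hb

To verify (\ref{dio}) we shall use the following lemma.

\begin{stm}{Lemma 4.1}
Let $\omega$ be an $\R^{1+d}$-valued function, analytic near a compact interval $\Delta$. Let $\mathcal K\subset\Z^{1+d}\setminus\{0\}$, and suppose $\max_\Delta|k\cdot\omega|\ge\gamma|k|^{-\tau}$ for all $k\in\mathcal K$. Then for almost every $x\in\Delta$ there are $\gamma',\tau'>0$ such that $|k\cdot\omega(x)|\ge\gamma'|k|^{-\tau'}$ for all $k\in\mathcal K$.
\end{stm}

{\bf Proof.} The linear combinations $f$ of the components of $\omega$ with $\max_\Delta|f|=1$ form a compact set of analytic functions. So there are $l\ge1$ and $c>0$ with $\max_{0\le j\le l}|f^{(j)}(x)|\ge c$ for all such $f$ and all $x\in\Delta$. Dividing $\Delta$ into short intervals and using (\ref{sub}), we get ${\rm meas}\{|f|<\ep\}\le C\ep^{1/l}$. For large $\tau'$, the measures of the sets $\{|k\cdot\omega|<\gamma'|k|^{-\tau'}\}$, $k\in\mathcal K$, therefore have a sum $O(\gamma'^{1/l})$. Now let $\gamma'\to0$. \hb

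\section{The elliptic triangle solutions}

Let $N=3$, and let $\gamma_{\beta,e}(2\pi)$ be the monodromy matrix of (\ref{hor}). We need the following part of the linear theory.

\begin{stm}{Proposition 5.1}
{\rm (\cite{HW}, Theorems 1.1--1.3, and \cite{HLS} for $\beta=9$.)} There are $e_c\in(0,1)$ and continuous functions $0<\beta_s<\beta_m\le b_-$ of $e\in(0,1)$, with the limits $3/4$, $3/4$ and $1$ at $e=0$, such that the following hold.

(i) The function $\beta_s$ is strictly decreasing. The functions $\beta_m$ and $b_-$ are strictly increasing on $(0,e_c]$ and are equal only at $e_c$. Moreover $\beta_m(e)\to0$ as $e\to1$.

(ii) The matrix $\gamma_{\beta,e}(2\pi)$ is linearly stable exactly in the regions $\{0<\beta<\beta_s(e)\}$ and $\{e<e_c,\ \beta_m(e)<\beta<b_-(e)\}$, where its eigenvalues are simple and non-real. Outside the closures of these regions it has an eigenvalue off the unit circle.

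(iii) It has exactly two eigenvalues on the unit circle if $\beta_s(e)<\beta<\beta_m(e)$, and none if $e>e_c$ and $\beta>\beta_m(e)$.
\end{stm}

Thus for fixed $\beta$ the linearly stable eccentricities in $(0,1)$ form an open stable interval $\cE_\beta$, possibly empty, whose closure does not contain $1$.

\begin{stm}{Lemma 5.2}
If $\cE_\beta\ne\emptyset$, the functions $1,\nu_1,\nu_2$ on $\cE_\beta$ are linearly independent over $\R$. The hypotheses on $\nu$ in Theorem 1.3 (i) fail at only finitely many points of $\cE_\beta$.
\end{stm}

{\bf Proof.} We have $\beta<\beta_m(e)$ for some $e$. This is clear in the first region of Proposition 5.1 (ii), and in the second one $\beta<b_-(e_c)=\beta_m(e_c)$. Increase $e$ until $\beta_m(e)$ first equals $\beta$. On an interval just before that point, $\beta_s(e)<\beta<\beta_m(e)$, so exactly two eigenvalues lie on the unit circle. For $e$ near $1$ none does.

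The characteristic polynomial of $\gamma_{\beta,e}(2\pi)$ is holomorphic in the disc $|e|<1$. Its discriminant is non-zero on $\cE_\beta$, so it has isolated zeros. The functions $\nu_j$ continue analytically along every path avoiding these zeros, and the eigenvalues remain $\exp(\pm2\pi i\nu_j)$. A relation $k_0+k_1\nu_1+k_2\nu_2=0$ with real coefficients persists under continuation, and gives
$$k_1\,{\rm Im}\,\nu_1+k_2\,{\rm Im}\,\nu_2=0 .$$
On the first interval found above, exactly one ${\rm Im}\,\nu_j$ is non-zero, so one of $k_1,k_2$ vanishes. Near $e=1$ both imaginary parts are non-zero, so the other coefficient vanishes as well. This proves the independence.

It follows that neither $\nu_1'\nu_2''-\nu_2'\nu_1''$ nor any $k\cdot\omega$ with $k\ne0$ vanishes identically. At an endpoint $\bar e\in[0,1)$ of $\cE_\beta$, the $\nu_j$ are convergent power series in a fractional power of $|e-\bar e|$. So the zeros of these functions cannot accumulate there, and are finite in number. Since $\nu$ is bounded, only finitely many $k$ of a given order can satisfy $k\cdot\omega=0$ somewhere. \hb

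{\bf Proof of Theorem 1.1.} On the harmonic of integer frequency $k$, the operator $A_0$ is a Hermitian $2\times2$ matrix with trace $2k^2+3$ and determinant $k^2(k^2-1)+\beta/4$. Hence $A_0>0$. By Lemma 5.2 and Theorem 1.3 (i), the solution is KAM stable for all but finitely many $e\in\cE_\beta$. By Lemmas 5.2 and 4.1, $\omega(e)$ is Diophantine for almost every $e\in\cE_\beta$, and Theorem 1.3 (ii) gives (ii).

By Proposition 5.1, for all but finitely many $e\notin\cE_\beta$ there is an eigenvalue of modulus greater than $1$. Consider the period map of $F$ on the $(u,e)$-space. The points whose forward orbits stay near its fixed point $(0,e)$ lie on a center-stable manifold of positive codimension. They form a null set, so the solution is not KAM stable. \hb

{\bf Proof of Corollary 1.4.} Let the primaries have masses with $m_1+m_2=1$, and let them lie on the real axis of the rotating frame. Formula (\ref{puls}) holds with $(X,Y)$ the position of the massless body and $U$ the potential of the primaries. The libration point is a point $a\in\C\setminus\R$. Its horizontal linearized equation is (\ref{hor}) with $\cW=\C$ and $\beta=27m_1m_2$ (cf. \cite{Da}), and the vertical one is $Y''+Y=0$.

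Theorem 2.2 holds for every non-zero vertical solution $Y$. Indeed, write $Y=\psi\cdot a$ with $\psi$ purely imaginary. Then $\exp(s\Omega)$ fixes the primaries and preserves $\Phi$, so the same proof gives $c\ge0$. If $c=0$, then $\xi=0$, and $\eta=-Y\psi/2$ contains $E^2$, which is again a contradiction.

The Hamiltonian is already time-periodic and needs no reduction. The normalizing changes alter $p\cdot dq-H\,dt$ by an exact form and a function of $t$ times $dt$. So (\ref{approx}) holds, and (\ref{act}) holds up to a constant. Thus $Q<0$, and exponential stability follows as above.

For KAM stability, $e$ is now an external parameter. Take an interval of eccentricities on which the normal form of Step 1 in Section 4 and the hypotheses of Theorem 1.3 (i) hold. Cover the pairs $(u,e)$, with $|u|\le1$ and $u$ regular for $e$, by the interiors of countably many half-size charts. For each chart let $\mathsf m_\rho(e)$ be the measure of the excluded actions. By (\ref{bad}), $\sum_j\mathsf m_{2^{-j}}$ is integrable. So for almost every $e$ we have $\mathsf m_{2^{-j}}(e)\to0$ in every chart. Step 4 with this fixed $e$ gives the density statement along $\rho=2^{-j}$, and hence for all $\rho$ after doubling $R$. \hb

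\section{The elliptic Maxwell rings}

Let $n\ge7$, and put
$$a_j=\exp(2\pi ij/n),\qquad L_k=\frac14\sum_{j=1}^{n-1}\frac{\sin^2(\pi jk/n)}{\sin^3(\pi j/n)},\qquad t=\frac1{m+L_1}.$$
The normalized central configuration has its satellites at $t^{-1/3}a_j$. In this section $t$ is a small parameter, and indices are taken modulo $n$. Put $\lambda_0=n-L_1$, and $\lambda_k=L_k-L_1$ for $k\ne0$. We collect some known properties of these sums.

\begin{stm}{Lemma 6.1}
We have $\lambda_k>0$ for $2\le k\le n-2$, and $\lambda_0\ne0$. With $c_n=\cot(\pi/2n)<2n/\pi$, we have $4L_1=L_2+c_n$ and $4L_1+L_2>2n$.
\end{stm}

{\bf Proof.} The differences $D_k=L_{k+1}-L_k$ satisfy $D_0>0$, $D_{n-1-k}=-D_k$, and
$$D_{k+1}-2D_k+D_{k-1}=-\sum_{j=1}^{n-1}\sin\frac{(2k+1)\pi j}n=-\cot\frac{(2k+1)\pi}{2n}<0\qquad\mbox{for }0<2k+1<n .$$
If $D_k\le0$ for such a $k$, then by concavity $D$ decreases strictly from $k$ to $[n/2]$, which contradicts the antisymmetry. So $L_k=L_{n-k}$ increases strictly up to $k=[n/2]$. By Moeckel and Sim\'o \cite{MoS}, $L_1<n$ for $n\le472$ and $L_1>n$ for $n\ge473$, so $\lambda_0\neq0$.

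Next, $4L_1-L_2=\sum\sin(\pi j/n)=c_n$. The last inequality, which is the condition of \cite{Moe}, thus reads $8L_1/n>2+c_n/n$. For $n=7$ the two sides are $2.634\ldots$ and $2.625\ldots$. The left side increases with $n$ by the convexity of $1/\sin$, and for $n=8$ it is $2.804\ldots>2+2/\pi$. \hb

We have $K=1+\frac12L+\frac32S$. Here, with the central body at $0$ included in the sums,
$$(L\xi)_j=t\sum_{l\ne j}m_l\frac{\xi_j-\xi_l}{|a_j-a_l|^3},\qquad
(S\xi)_j=t\sum_{l\ne j}m_l\frac{(a_j-a_l)^2(\bar\xi_j-\bar\xi_l)}{|a_j-a_l|^5}.$$
For $2\le k\le n-1$ let $b_k$ displace the satellites by $a_j^k$ and fix the center. Let $b_0$ be $\sqrt{m/(m+n)}$ times the displacement of the satellites by $1$ and of the center by $-n/m$. These vectors have equal norms and form an orthogonal complex basis of $\cW$. Using $(a_j-a_l)^2=-a_ja_l|a_j-a_l|^2$ for two satellites, we find
$$Lb_k=(1+t\lambda_k)b_k,\qquad Sb_{1+j}=S_jb_{1-j},\qquad S_j^2=(1-\sigma_jt)^2-\epsilon_jt^2 .$$
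Here $S_j\to1$ as $t\to0$, and
$$(\sigma_j,\epsilon_j)=(L_j,0)\ \mbox{ for }2\le j\le n-2,\qquad(\sigma_{\pm1},\epsilon_{\pm1})=(L_1-n/2,\ n^2/4).$$

Fix $j\ne0$ and write $\lambda_\pm=\lambda_{1\pm j}$. On the functions $x\exp(i\nu\theta)b_{1+j}+\bar y\exp(-i\nu\theta)b_{1-j}$, the operator $2A_0$ acts as a symmetric $2\times2$ matrix with positive diagonal and determinant
$$P_j(\nu)=\big(2(\nu+1)^2+1+t\lambda_+\big)\big(2(\nu-1)^2+1+t\lambda_-\big)-9S_j^2 .$$
We have $P_{-j}(\nu)=P_j(-\nu)$, and $P_j=4\nu^2(\nu^2-1)$ at $t=0$.

\begin{stm}{Lemma 6.2}
For small $t>0$ we have $A_0>0$, and the circular solution is linearly stable. Its exponents are algebraic functions of $t$. The linear span $\cS$ of the vectors $\omega|_{e=0}$, as $t$ varies, contains a vector $(0,b^*)$ with all $b^*_j>0$.
\end{stm}

{\bf Proof.} We have
$$P_j(0)=3(\lambda_++\lambda_-+6\sigma_j)t+O(t^2),\qquad P_j(1)=\Sigma_jt+O(t^2),\qquad\Sigma_j=\lambda_++9\lambda_-+18\sigma_j .$$
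The root of $P_j$ near $1$ is $1-\Sigma_jt/8+\varkappa_jt^2+O(t^3)$, where
$$8\varkappa_j=-\frac5{16}\Sigma_j^2+9(\lambda_-+\sigma_j)^2-9\epsilon_j .$$
The number $\lambda_++\lambda_-+6\sigma_j$ is positive by Lemma 6.1, as it equals $4L_1+L_2-2n$ for $j=\pm1$. We claim that $\Sigma_j>0$ and $\varkappa_j<0$. Given the former, the latter holds if $|\lambda_-+\sigma_j|\le\Sigma_j/6$ or $(\lambda_-+\sigma_j)^2\le\epsilon_j$.

For $2\le j\le n-2$ we have $\lambda_\pm\ge0$ and $\sigma_j>0$, so $0<\lambda_-+\sigma_j\le\Sigma_j/9$. For $j=1$ we have $\Sigma_1=8L_1+L_2$ and $\lambda_-+\sigma_1=n/2$. For $j=-1$, Lemma 6.1 gives $2L_2+c_n>2n$, and so
$$\Sigma_{-1}=11L_2+2c_n-8n>3n-\frac72c_n>0,\qquad\lambda_-+\sigma_{-1}=L_2-\frac n2 .$$
If $L_2\le n$, then $(L_2-n/2)^2\le n^2/4$. If $L_2>n$, then $\Sigma_{-1}>11L_2-8n>6(L_2-n/2)$. The claim follows.

For small $t$, every $P_j$ is thus positive at all integers, and so $A_0>0$. It has four simple real roots. The positive ones are the {\it fast} root found above and a {\it slow} root $s_j\sqrt t+O(t)$ with $s_j>0$. The energy of the corresponding solution is a positive multiple of $\nu((\nu+1)|x|^2+(\nu-1)|y|^2)$, which has the sign of $\nu P_j'(\nu)$. It is positive for the fast root and negative for the slow one. The vertical modes are harmonic oscillators. Hence the exponents at $e=0$ are
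$$-s_j\sqrt t+O(t),\qquad 1-\frac{\Sigma_j}8t+\varkappa_jt^2+O(t^3),\qquad\sqrt{1+t\lambda_k},$$
for $1\le j\le n-1$ and $k=0,2,\dots,n-2$.

These are convergent series in $\sqrt t$, and each coefficient vector of $\omega$ lies in $\cS$. The coefficient of $\sqrt t$ is negative in the slow entries and zero elsewhere. The coefficient of $t^2$ has first entry $0$, fast entries $\varkappa_j<0$ and vertical entries $-\lambda_k^2/8<0$. A combination of these two vectors has the required form. \hb

{\bf Proof of Theorem 1.2.} We first check, by the index argument used in \cite{HLS} and \cite{HLO}, that $[0,e_*]$ is a stable interval for small $t$. By Lemmas 6.2 and 2.1, $A_e>0$. At $t=0$ the operator $A_e$ is a direct sum of $n-1$ copies of the three-body operator with $\beta=0$. On antiperiodic functions each copy has Morse index $2$ and nullity $0$ by \cite{HLS}. So for small $t$ and $e\le e_*$, the antiperiodic index of $A_e$ is $2n-2$ and the nullity is $0$.

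Let $\varpi$ run from $1$ to $-1$ along a half of the unit circle. The Morse index for the boundary condition $\xi(\theta+2\pi)=\varpi\xi(\theta)$ of the complexified operator then changes, up to an overall sign, by the sum of the Krein signatures of the eigenvalues passed (cf. \cite{Lo}, Chapter 9). At most $2n-2$ eigenvalues lie on the open half circle. Hence there are exactly $2n-2$, all of the same Krein type, and (\ref{hor}) is strongly linearly stable. For (\ref{ver}), since $\lambda_k\ne0$, Sturm's comparison theorem places each rotation number in $(\frac12,1)\cup(1,\frac32)$. So these scalar equations are strongly linearly stable too.

Write $\omega(t,e)$ for the analytic continuation in $e\in[0,e_*]$ of the circular exponents. Let $\mathcal K$ be the set of integer vectors not orthogonal to $\cS$. In any compact interval $\Delta$ of small positive $t$ there are finitely many rational $t_l$ such that the vectors $\omega(t_l,0)$ span $\cS$. Their entries are algebraic numbers. So Liouville's inequality gives $\gamma,\tau>0$ with
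$$\max_l|k\cdot\omega(t_l,0)|\ge\gamma|k|^{-\tau}\qquad\mbox{for all }k\in\mathcal K .$$
Apply Lemma 4.1 first in $t\in\Delta$ with $e=0$, and then in $e\in[0,e_*]$ with $t$ fixed. For almost every $t$, and then for almost every $e$, we get $|k\cdot\omega(t,e)|\ge\gamma'|k|^{-\tau'}$ for all $k\in\mathcal K$.

Choose $(1,\nu^*)\in\cS$, and $b^*$ as in Lemma 6.2. Every $k\notin\Lambda$ belongs to $\mathcal K$, so (\ref{dio}) holds. Theorem 1.3 (ii) completes the proof. \hb

\section{Appendix. A KAM lemma with parameters}

The following lemma is classical in substance, and its proof follows the scheme of P\"oschel \cite{Po}. We include it because we need both parameter derivatives and a smallness condition polynomial in $\gamma$.

Let $B\subset\R^{d+2}$ be a compact convex set with interior, and give $C^d(B,\C)$ a Banach algebra norm $\|\cdot\|$. For a holomorphic function with values in this algebra, let $\|f\|_{r,s}$ be the supremum of its norm on
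$$\{(y,\phi)\in\C^{d+2}\times(\C/2\pi\Z)^{d+2}\;|\;|y|<r,\ |{\rm Im}\,\phi|<s\}.$$

\begin{stm}{Lemma A.}
Given $B$, $M,\tau>0$ and $s\in(0,1)$, there are $c,C>0$ with the following property. Let $r,\gamma\in(0,1)$, and let $\omega\cdot y+P$ be a real Hamiltonian with $\|\omega\|\le M$, $\|P\|_{r,s}\le\ep r$ and $\ep\le c\gamma^{3d+3}$. Then there are real $\omega_*$, $Y(\phi)$ and $\Theta(\phi)$, depending on the parameter in $B$ and holomorphic in $|{\rm Im}\,\phi|<s/2$, with
$$\|\omega_*-\omega\|\le C\ep,\qquad\|Y(\phi)\|+\|\Theta(\phi)\|\le C\ep^{1/3}.$$
At each parameter where $|k\cdot\omega_*|\ge\gamma|k|^{-\tau}$ for all integer $k\ne0$, the map $\phi\mapsto(Y(\phi),\phi+\Theta(\phi))$ takes the linear flow with frequency $\omega_*$ to the Hamiltonian flow.
\end{stm}

{\bf Proof.} Start from $(\omega_0,P_0,r_0,s_0)=(\omega,P,r,s)$, and put
$$\ep_j=\ep^{(5/4)^j},\quad\eta_j=\ep_j^{1/3},\quad r_{j+1}=\eta_jr_j,\quad\sigma_j=2^{-j-4}s,\quad s_{j+1}=s_j-4\sigma_j,\quad N_j=\ep_j^{-1/(2\tau+2)}.$$
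Assume $\|\omega_j\|\le M+1$ and $\|P_j\|_{r_j,s_j}\le\ep_jr_j$. Let $R=\sum R_k(y)\exp(ik\cdot\phi)$ be the Taylor polynomial of $P_j$ of degree one in $y$, truncated to $|k|\le N_j$. For small $c$, Cauchy's estimates give
$$\|R\|_{r_j,s_j-\sigma_j}\le C\sigma_j^{-d-2}\ep_jr_j,\qquad\|P_j-R\|_{2r_{j+1},s_j-2\sigma_j}\le C\eta_j^2\ep_jr_j .$$
Take a smooth even function $\psi$ equal to $0$ on $[-\frac14,\frac14]$ and to $1$ outside $(-\frac12,\frac12)$. On all of $B$ define
$$\omega_{j+1}=\omega_j+\partial_yR_0,\qquad\Xi=\sum_{k\ne0}\frac{\psi(\gamma^{-1}|k|^\tau\,k\cdot\omega_j)}{i\,k\cdot\omega_j}\,R_k(y)\exp(ik\cdot\phi).$$
The fraction has norm at most $C(\gamma^{-1}|k|^\tau)^{d+1}|k|^d$. Hence, with $\tau_2$ depending only on $d$ and $\tau$,
$$\|\Xi\|_{r_j,s_j-\sigma_j}\le C\gamma^{-d-1}\sigma_j^{-\tau_2}\ep_jr_j\le\sigma_j^{d+3}\eta_j^2r_j .$$
The last inequality holds for small $c$, because $\gamma^{-d-1}\eta_j\le c^{1/3}\eta_j/\eta_0$ and $\eta_j/\eta_0$ decays faster than any geometric sequence.

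Let $\mathcal Lf=\{f,\Xi\}=f_\phi\cdot\Xi_y-f_y\cdot\Xi_\phi$. Cauchy's estimates for the Lie series hold in any Banach algebra, and give
\begin{equation}\label{lie}
\|\exp(t\mathcal L)f-f\|_{r_{j+1},s_{j+1}}\le C\eta_j\|f\|_{2r_{j+1},s_j-2\sigma_j},\qquad0\le t\le1 .
\end{equation}
They also bound $\mathcal LR$ and $\mathcal LR_0$ by $C\eta_j^2\ep_jr_j$ in the norm $\|\cdot\|_{r_j/2,s_j-2\sigma_j}$. Define
$$P_{j+1}=\exp(\mathcal L)(P_j-R)+\int_0^1\exp(t\mathcal L)\,\mathcal L\big((1-t)R_0+tR\big)\,dt .$$
Then $\|P_{j+1}\|_{r_{j+1},s_{j+1}}\le C\ep_j^{4/3}r_{j+1}\le\ep_{j+1}r_{j+1}$ and $\|\omega_{j+1}-\omega_j\|\le C\ep_j$. So the induction continues, and $\omega_j\to\omega_*$ with $\|\omega_*-\omega_j\|\le C\ep_j$.

Let $\Psi_j=(Y_j,\phi+\Theta_j)$ be the composition of the time-one maps of the first $j$ functions $\Xi$. By (\ref{lie}) and the bound $\Xi_y=O(\eta_j^2)$, the increments of $Y_j$ and $\Theta_j$ are $O(\eta_j)$ in the norm $\|\cdot\|_{r_{j+1},s_{j+1}}$. So at $y=0$ they converge to functions $Y$ and $\Theta$ with the stated bounds.

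Now fix a parameter at which $\omega_*$ satisfies the Diophantine condition. For $0<|k|\le N_j$ we have
$$|k\cdot(\omega_j-\omega_*)|\le C\ep_j^{1/2}|k|^{-\tau}\le\frac\gamma2|k|^{-\tau}.$$
So all the cut-off factors equal $1$, and $\mathcal L(\omega_j\cdot y)=R_0-R$. By Taylor's formula, $\Psi_j$ therefore transforms the given Hamiltonian into $\omega_j\cdot y+P_j$, up to a constant.

On the real torus $y=0$, the vector field of $P_j$ is $O(\ep_jr_j)$ in $y$ and $O(\ep_j)$ in $\phi$, while $\partial_y\Psi_j=O(1/r_j)$ and $\partial_\phi\Psi_j=O(1)$. Hence the original vector field at $\Psi_j(0,\phi)$ differs from $\omega_j\cdot\partial_\phi\Psi_j(0,\phi)$ by $O(\ep_j)$. Letting $j\to\infty$ proves the lemma. \hb

\end{document}
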